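# Diameter and Radius of a Weighted Graph on a Fixed Surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider undirected edge-weighted graphs with $n$ vertices on a fixed surface, orientable or not. We give a randomized algorithm that computes all eccentricities exactly, and hence the diameter and the radius, in $n^{4/3+o(1)}$ time. Earlier exponents for positive genus were close to $2$, and the best published bound for planar graphs is $\tilde O(n^{3/2})$. We also give a matching reduction: an $O(n^c)$-time diameter algorithm for the projective plane solves Convolution-3SUM on $m$ numbers in $m^{3c/2+o(1)}$ time.

## 1 Introduction

Let $G$ be a connected graph with positive edge lengths and shortest-path metric $d_G$. The *eccentricity* of a vertex $u$ is $\mathrm{ecc}(u):=\max_v d_G(u,v)$. The largest eccentricity is the *diameter* of $G$, and the smallest is its *radius*.

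In a sparse graph, running Dijkstra's algorithm from every vertex finds these values in near-quadratic time. Under the strong exponential-time hypothesis, the exponent $2$ cannot be lowered in general [18]. We ask for the right exponent when the graph is drawn on a surface of bounded genus.

### 1.1 Previous Work

Cabello [5] gave the first truly subquadratic algorithm for planar graphs, with running time $\tilde O(n^{11/6})$. Gawrychowski et al. [10] improved it to $\tilde O(n^{5/3})$. Recently, Fredslund-Hansen et al. [9] obtained $\tilde O(n^{8/5})$ for unweighted graphs, and Zheng and Prigan [21] obtained $\tilde O(n^{3/2})$ for weighted directed graphs.

The bounds for other surfaces are much weaker. For unweighted graphs of any fixed Euler genus, Kluk et al. [11] achieve $O(n^{2-1/25})$. Such graphs exclude some clique $K_h$ as a minor, so the $\tilde O(n^{2-1/(2h-2)})$ bound of Chan et al. [6] also applies. Zheng [20] extended truly subquadratic algorithms to weighted minor-free graphs.

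Abboud et al. [2] asked whether the planar diameter admits an almost-linear algorithm or a superlinear lower bound. We address this question for graphs of bounded genus, where, to our knowledge, neither was known.

**Table 1.** Time to compute the exact diameter of an undirected graph.

| Graphs | Earlier bound | This paper |
|---|---|---|
| Planar, weighted | $\tilde O(n^{3/2})$ [21] | $n^{4/3+o(1)}$ |
| Bounded genus, unweighted | $O(n^{2-1/25})$ [11]; $\tilde O(n^{2-1/(2h-2)})$ [6] | $n^{4/3+o(1)}$ |
| Bounded genus, weighted | truly subquadratic [20] | $n^{4/3+o(1)}$, with a matching reduction |

### 1.2 Results

We compute all eccentricities in $n^{4/3+o(1)}$ time on every fixed surface (Theorem 9). The bound survives the addition of a constant number of apex vertices (Corollary 13).

We then reduce Convolution-3SUM to the diameter of projective-planar graphs (Theorem 17). Let $\mu\le2$ be the best randomized exponent for Convolution-3SUM. Our two theorems place the exponent of the weighted diameter problem on graphs of Euler genus at most $g$, for every fixed $g\ge1$, in the interval
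$$[\,2\mu/3,\ 4/3\,].$$
If $\mu=2$, the exponent is exactly $4/3$. We do not assume this, and a small saving for 3SUM changes little: $\mu=1.99$ still gives a lower bound above $1.326$. An almost-linear diameter algorithm would imply $\mu\le3/2$.

The plan of the algorithm has a parallel in the work of Arseneva et al. [3] on the rectilinear link diameter. They write their metric as a minimum of constantly many distances in an auxiliary graph. They compute an estimate and then verify it by examining only the pairs that could beat it. The verification is fast because they first group candidates by one endpoint, and then reverse the map to group them by the other. Our algorithm has three similar steps, though each needs a different implementation.

We use several known ideas:

- Gluing a bounded number of copies of a cut-open surface follows Kutz [12].
- The sampling analysis is in the style of Clarkson and Shor [7].
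- Alternating between two sides to reach the exponent $4/3$ is familiar from Hopcroft's problem [13].
- Describing a Voronoi cell through the preorder of a shortest-path tree appears in [10, 21].
- The grid in Section 5 is adapted from Abboud and Dahlgaard [1].

### 1.3 Preliminaries

The input $G$ is simple, connected and undirected. Its edge lengths are positive integers with polylogarithmically many bits. Its Euler genus $g$ is a constant, so a cellular embedding can be found in linear time [14]. Hidden constants depend on $g$, and $\tilde O$ hides factors polylogarithmic in $n$. "With high probability" means with probability $1-n^{-c}$ for any chosen constant $c$.

A *Davenport–Schinzel sequence of order $s$* has no two equal neighbors and no alternating subsequence $a,b,a,b,\dots$ of length $s+2$. For fixed $s$, such a sequence on $r\ge2$ symbols has length $O(r\log r)$ [19].

We use the following oracle as a black box. The faster construction in [15] would also do.

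**Lemma 1** (Boneh et al. [4]). *A weighted undirected planar graph of size $n$ can be preprocessed in $\tilde O(n^{4/3})$ time so that any distance can be reported in $\tilde O(1)$ time.*

## 2 Graph of Unfolded Distances

We first express distances in $G$ through a planar graph of linear size. If $g=0$, that graph is $G$ itself, so assume $g\ge1$.

Let $T$ be a shortest-path tree of $G$. Take a spanning tree of the dual graph that crosses no edge of $T$, and let $X$ be the set of the $g$ edges used by neither tree. Let $K$ consist of $X$ and the *root paths*, that is, the paths in $T$ from the root to the endpoints of $X$. Cutting the surface along $K$ gives a closed disk $D$ [8]. On its boundary, every edge of $K$ occurs twice and every vertex $x$ of $K$ occurs $\deg_K(x)$ times.

Split $K$ at the root, at the endpoints of $X$, and at its vertices of degree at least three. This gives $O(g)$ paths, which we call *seams*. Each seam appears as two *twin arcs* on the boundary of $D$.

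**Definition 2 (Unfolded graph).** Start with one copy of $D$ and perform $\ell$ rounds. In each round, for every arc on the current boundary, glue on a fresh copy of $D$ along the twin of that arc, matching the vertices and edges of the seam. Let $H$ be the resulting graph. The vertices of $H$ that come from a vertex $u$ of $G$ are the *lifts* of $u$. We fix one lift $u^\circ$ in the first copy.

Gluing two disks along a boundary arc gives a disk, where one of them may have to be mirrored. Thus $H$ is a connected plane graph, whether or not the surface is orientable.

**Lemma 3.** *For a suitable $\ell=O(g^2)$, the graph $H$ has size $O(n)$, every vertex of $G$ has at most $k=O(1)$ lifts, and*
$$d_G(u,v)=\min\{d_H(\tilde u,v^\circ):\tilde u\text{ is a lift of }u\}.$$

*Proof.* The number of copies of $D$ depends only on $g$, which gives both size bounds. Every path in $H$ projects to a walk in $G$ of the same length. So it suffices to lift one shortest path from $v$ to $u$, starting at $v^\circ$.

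Choose such a path $P$ with as few edges outside $T$ as possible. If two vertices of $P$ lie on the same root path, then $P$ follows $T$ between them, since otherwise we could substitute the tree path. Hence $P$ meets each root path in at most one subpath. We can therefore split $P$ into $O(g)$ pieces, each of which either lies in a seam or has no edge and no interior vertex in $K$. Every piece is the image of a path in $D$.

We lift the pieces in order. Before each piece, we may have to move from one occurrence of a vertex $x$ in $D$ to another. These occurrences correspond to the angles between consecutive edges of $K$ at $x$. Passing to the copy glued along such an edge replaces one angle by the next, without leaving the current vertex of $H$. Thus $\deg_K(x)=O(g)$ changes of copy suffice per piece, and $O(g^2)$ suffice in total. ∎

We need access to the paths of $H$ as well as their lengths. We obtain it from the oracle by storing random samples in low-order digits.

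**Lemma 4.** *In $\tilde O(n^{4/3})$ time we can perturb and preprocess $H$ so that, with high probability, the following hold.*

*(a) The perturbed metric $d$ satisfies $d_H\le d<d_H+1/2$.*

*(b) Any two vertices $x,y$ are joined by a unique shortest path $P(x,y)$.*

*(c) We can report $d(x,y)$, the number of edges of $P(x,y)$, and its $i$-th edge in $\tilde O(1)$ time.*

*Proof.* Number the edges of $H$. For each $j\le\log_2|E(H)|+2$, draw $\Theta(\log n)$ independent samples, each containing every edge independently with probability $2^{-j}$. Append these fractional digits to the length of an edge $e$:

- a random integer from a sufficiently large polynomial range;
- the digit $1$;
- for each sample, two digits: $1$ and the number of $e$ if $e$ is in the sample, and two zeros otherwise.

Use a polynomial base so large that, in every position, the sum over all edges is less than a quarter of the base. Then no carries occur along a path, and (a) holds. By the isolation lemma [16], the first digit already makes all shortest paths unique with high probability. This proves (b) and shows that the paths do not depend on the samples.

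Apply Lemma 1 to these lengths, which have polylogarithmically many bits. The value $d(x,y)$ reveals the number $q$ of edges of $P(x,y)$. It also reveals each edge that is the only member of some sample on that path.

Call an edge of the path *central* if at most $3q/4$ edges lie on each side of it. At least $q/2$ edges are central. For $2q\le2^j<4q$, a sample reveals a central edge with probability at least $(q/2)2^{-j}(1-q2^{-j})\ge1/16$. So, with high probability, every nontrivial shortest path has a revealed central edge.

We find the position of each revealed edge by querying its endpoints from $x$. We then recurse on the appropriate side of a central edge. After $O(\log n)$ steps we reach the $i$-th edge. ∎

From now on we assume that this preprocessing succeeded. By Lemma 3, we can evaluate $d_G$ in $\tilde O(1)$ time.

Let $T_s$ be the shortest-path tree of $H$ rooted at $s$. Its *preorder* visits children clockwise, starting after the parent edge, or at a fixed edge in the case of the root. Binary search finds the last common vertex of $P(s,x)$ and $P(s,y)$. Hence we can compare $x$ and $y$ in this preorder in $\tilde O(1)$ time.

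## 3 Characterization via Separating Cycles

In this section we work in $H$. A *source* is a vertex $s$ with a real offset $w(s)$. Put $\rho_s(x)=w(s)+d(s,x)$, and assume that distinct sources have distinct values at every vertex. We say that $s$ *beats* $t$ at $x$ if $\rho_s(x)<\rho_t(x)$.

If $s$ beats $t$ at $x$, then it does so at every vertex $y$ of $P(s,x)$, because
$$\rho_s(y)=\rho_s(x)-d(y,x)<\rho_t(x)-d(y,x)\le\rho_t(y).\tag{1}$$
In particular, the vertices of $P(\alpha,v)$ at which another source beats $\alpha$ form a suffix of that path.

**Definition 5 (Key).** Fix a source $\alpha$ and a vertex $v$. For a source $s\ne\alpha$, let $x$ be the first vertex of $P(\alpha,v)$ at which $s$ beats $\alpha$. The *key* $\kappa_v(s)$ is the pair consisting of the position of $x$ on the path and $\rho_s(x)$. If there is no such vertex, the key is $\infty$. Keys are compared lexicographically.

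A key can be found by binary search in $\tilde O(1)$ time. It is finite exactly when $s$ beats $\alpha$ at $v$. Finite keys of distinct sources are distinct.

Now fix three distinct sources $\alpha,\beta,\gamma$. The *cell* of one of them is the set of vertices at which it beats the other two. Give each vertex $v$ outside the cell of $\alpha$ the *color* $\beta$ or $\gamma$, according to which has the smaller key. We order the colored vertices by the preorder of $T_\alpha$. Our goal is to find where the color changes, even if one color is very rare.

If $\alpha$ is outside its own cell, the comparison of keys is decided at the first vertex of every path, and all colors agree. So suppose that $\alpha$ is in its cell.

For a colored vertex $v$, let $e_v=y_vx_v$ be the edge on which $P(\alpha,v)$ leaves the cell of $\alpha$, with $y_v$ inside. By Definition 5, the color of $v$ is the source whose cell contains $x_v$.

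Let $v<v'$ have color $\gamma$, and suppose that $e_v\ne e_{v'}$. Join $y_v$ to $y_{v'}$ in $T_\alpha$, and join $x_v$ to $x_{v'}$ in $T_\gamma$. By (1), these paths lie in the cells of $\alpha$ and $\gamma$, respectively. Together with $e_v$ and $e_{v'}$ they form a simple cycle $C(v,v')$. We orient it so that $e_v$ is traversed from $y_v$ to $x_v$.

**Definition 6 (Open pair).** A pair $v<v'$ of color $\gamma$ is *open* if $e_v\ne e_{v'}$ and $\beta$ lies strictly on the right side of $C(v,v')$.

**Theorem 7.** *Let $v<v'$ have color $\gamma$. If the pair is open, all vertices of color $\beta$ lie between $v$ and $v'$. Otherwise, none does.*

*Proof.* If $e_v=e_{v'}$, every vertex between $v$ and $v'$ lies in the subtree of $x_v$ and so has color $\gamma$. Assume that the two edges differ, and write $C=C(v,v')$.

By (1), the cell of $\alpha$ spans a subtree of $T_\alpha$ containing the root. Contract this subtree. The cycle $C$ stays simple, and no remaining edge changes its side of $C$. Around the contracted vertex, the edges $e_u$ appear clockwise in the preorder of the vertices $u$.

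Let $u$ have color $\beta$. Then $e_u$ lies on the right of $C$ if and only if $v<u<v'$. The path $P(\beta,x_u)$ stays in the cell of $\beta$, so it avoids $C$. Thus $\beta$ and $e_u$ lie on the same side of $C$, which proves both statements. ∎

**Corollary 8.** *The colors contain no alternating subsequence of length four. Given a sorted array of colored vertices, its at most two color changes can be located in $\tilde O(1)$ time.*

*Proof.* Theorem 7 excludes the subsequence $\gamma,\beta,\gamma,\beta$. Exchanging $\beta$ and $\gamma$ excludes the other alternation.

We next show how to test whether a pair with $e_v\neq e_{v'}$ is open. Let $\zeta$ be whichever of $\alpha,\gamma$ beats the other at the vertex $\beta$. Consider the union of $e_v$, $e_{v'}$ and the paths
$$P(\alpha,y_v),\quad P(\alpha,y_{v'}),\quad P(\gamma,x_v),\quad P(\gamma,x_{v'}),\quad P(\zeta,\beta).$$
By (1), the paths from $\alpha$ are disjoint from the paths from $\gamma$. So this union consists of two trees joined by two edges, and $C(v,v')$ is its only cycle. Each branching in the trees is the last common vertex of two paths from one source. Using Lemma 4, we find these $O(1)$ vertices and the incident edges in $\tilde O(1)$ time. The cyclic orders of these edges in $H$ determine the side of the cycle that contains $\beta$.

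If the two ends of the array have different colors, there is exactly one change, and binary search finds it. Otherwise assume by symmetry that both ends have color $\gamma$. We maintain entries $v<v'$ of color $\gamma$ that enclose all entries of color $\beta$. Let $u$ be the middle entry between them.

- If $u$ has color $\beta$, two ordinary binary searches find the changes.
- If $u$ has color $\gamma$ and $(v,u)$ is open, continue with $(v,u)$.
- Otherwise, continue with $(u,v')$.

Theorem 7 preserves the invariant. If $v$ and $v'$ become adjacent, the color $\beta$ does not occur. ∎

## 4 Computing All Eccentricities

**Theorem 9.** *For fixed $g$, all eccentricities of an $n$-vertex weighted undirected graph of Euler genus at most $g$ can be computed in $n^{4/3+o(1)}$ time, with high probability.*

The proof has two parts. We first cover the pairs that beat an estimate by small subproblems. We then apply this cover in both directions.

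### 4.1 Verifying an Estimate

Let $S$ be a set of $m$ vertices of $G$, called *sites*, with integer offsets $w(c)$. Let $W$ be a nonempty set of vertices, called *targets*. For a sample $R\subseteq S$, a pair $(c,v)\in S\times W$ is a *violation* if
$$w(c)+d_G(c,v)>\max_{a\in R}\bigl(w(a)+d_G(a,v)\bigr).$$

**Lemma 10.** *Let $2\le r<m$, and let $R$ be a uniformly random $r$-subset of $S$. In $\tilde O(r^2(m+|W|))$ time we can cover all violations by products $S_i\times W_i\subseteq S\times W$ with*
$$|S_i|\le\lceil m/r\rceil,\qquad |W_i|\le\lceil |W|/r^2\rceil.$$
*The expected number of products is $O(r^2\log r)$.*

*Proof.* Make every lift of a site $c$ a source with offset $w(c)$. Break ties by adding distinct positive amounts smaller than the last digit of Lemma 4. Identify a target $v$ with $v^\circ$, and let $\rho_c(v)$ be the minimum of $\rho_\gamma(v)$ over the lifts $\gamma$ of $c$. By Lemmas 3 and 4,
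$$\lfloor\rho_c(v)\rfloor=w(c)+d_G(c,v).$$

*Types and conflicts.* For a target $v$, let $a\in R$ maximize $\rho_a(v)$, and let $\alpha$ be the lift of $a$ that attains this value. Take keys with respect to $\alpha$. For a site $c\ne a$, let $\kappa_v(c)$ be the smallest key of a lift of $c$.

All sites of $R\setminus\{a\}$ have finite keys. Let $b$ be the one with the largest key, and let $\beta$ be the lift of $b$ that attains it. The *type* of $v$ is $(\alpha,\beta)$. There are at most $k^2r^2$ types.

A site $c\notin R$ *conflicts* with $v$ if $\kappa_v(c)>\kappa_v(\beta)$. If $(c,v)$ is a violation, no lift of $c$ beats $\alpha$ at $v$, so $\kappa_v(c)=\infty$. Thus every violation is a conflict.

*The products.* Sort the targets of each type $(\alpha,\beta)$ by the preorder of $T_\alpha$. A site $c$ conflicts with such a target exactly when the target has color $\beta$ with respect to $(\alpha,\beta,\gamma)$ for every lift $\gamma$ of $c$. By Corollary 8, these targets form at most $k+1$ intervals of the array, and we find them in $\tilde O(1)$ time.

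Cut each array into consecutive blocks of size $s=\lceil|W|/r^2\rceil$, where the last block may be shorter. There are $O(r^2)$ blocks. For each block $I$, compute the list $L(I)$ of sites that conflict with some target of $I$. Cut $L(I)$ into groups of size $\lceil m/r\rceil$, again allowing a shorter last one, and output the product of each group with $I$.

This takes the claimed time, and the number of products is at most
$$O(r^2)+\frac rm\sum_I|L(I)|.$$
It remains to show that a uniformly random site $c\notin R$ lies in $O(r\log r)$ lists in expectation.

*Counting conflicts.* Suppose that $c$ conflicts with $t_1$ targets, which have $t_2$ distinct types. An interval of length $q$ meets at most $2+q/s$ blocks. So $c$ lies in at most
$$t_1/s+2(k+1)t_2\tag{2}$$
lists. Condition on $R'=R\cup\{c\}$. Then $c$ is uniform in $R'$.

For a given target $v$, at most two choices of $c$ give a conflict. One is the site $a^*\in R'$ that maximizes $\rho_{a^*}(v)$. For any other choice we have $a=a^*$, and $c$ must have the largest key in $R'\setminus\{a^*\}$. Hence $\mathbb E[t_1/s]\le 2|W|/((r+1)s)\le2r$.

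To bound $t_2$, fix a site $a\in R'$ and a lift $\alpha$ of $a$, and take keys with respect to $\alpha$. List, in the preorder of $T_\alpha$, the targets at which at most one site of $Y=R'\setminus\{a\}$ has an infinite key. At each listed target, the keys order $Y$ strictly. Call its largest and second largest sites, in that order, the *leading pair*.

We claim that there are $O(r\log r)$ distinct leading pairs. First consider two sites $b,b'\in Y$ and listed targets $v_1<\dots<v_{2q}$, where $b$ has the smaller key at odd indices and $b'$ at even indices. Let $\beta_i$ be the lift attaining the key of $b$ at $v_{2i-1}$, and let $\gamma_i$ be the lift attaining the key of $b'$ at $v_{2i}$. If $(\beta_i,\gamma_i)=(\beta_j,\gamma_j)$ for some $i<j$, the four corresponding targets alternate in color, contrary to Corollary 8. Therefore $q\le k^2$.

It follows that, for any nonempty $Y'\subseteq Y$, the sites of largest key in $Y'$ form a Davenport–Schinzel sequence of order $2k^2$ along the list, once equal neighbors are merged. So the largest site of $Y'$ changes $O(r\log r)$ times.

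Now put each site of $Y$ into $Y'$ independently with probability $1/2$. Suppose that consecutive targets have different leading pairs $(c,b)$ and $(c',b')$.

- If $c\ne c'$, the largest site of $Y'$ changes whenever $c,c'\in Y'$.
- If $c=c'$, it changes whenever $b,b'\in Y'$ and $c\notin Y'$.

In either case it changes with probability at least $1/8$. Taking expectations proves the claim.

If $c$ conflicts with a target of type $(\alpha,\beta)$ for the sample $R'\setminus\{c\}$, then that target is listed for $\alpha$. Its leading pair is $(c,b)$, where $\beta$ is a lift of $b$. There are at most $k(r+1)$ choices of $\alpha$, and at most $k$ choices of $\beta$ for each leading pair. So there are $O(r^2\log r)$ such triples $(\alpha,\beta,c)$. Dividing by $r+1$ gives $\mathbb E[t_2]=O(r\log r)$, and (2) completes the proof. ∎

### 4.2 Reversing the Roles

For vertex sets $A$ and $B$, let $\mathrm{Far}(A,B)$ be the problem of computing $\max_{v\in B}d_G(u,v)$ for every $u\in A$.

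**Lemma 11.** *Let $r\ge2$ and $|A|,|B|>r^3$. In $\tilde O(r^3(|A|+|B|))$ time we can reduce $\mathrm{Far}(A,B)$ to an expected $O(r^2\log r)$ instances $\mathrm{Far}(A_i,B_i)$. We may choose either of the following guarantees:*

*(a) $|A_i|\le\lceil|A|/r^2\rceil$ and $|B_i|\le\lceil|B|/r\rceil$;*

*(b) $|A_i|\le\lceil|A|/r\rceil$ and $|B_i|\le\lceil|B|/r^2\rceil$.*

*Proof.* In both cases we compute for each $u\in A$ an estimate $\tau_u$, which is its distance to some vertex of $B$. We then cover all pairs with $d_G(u,v)>\tau_u$ by products. The answer for $u$ is the maximum of $\tau_u$ and its answers in the subproblems.

For (a), apply Lemma 10 with sites $B$, zero offsets and targets $A$, and let $\tau_u=\max_{v\in R}d_G(u,v)$.

For (b), draw a uniformly random set $Q\subseteq B$ of size $r^3$, and let $\tau_u=\max_{v\in Q}d_G(u,v)$. Apply Lemma 10 with sites $A$, offsets $-\tau_u$, targets $B$ and an independent sample $R\subseteq A$. Compute
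$$B^*=\{v\in B: d_G(a,v)>\tau_a\text{ for some }a\in R\}.$$
If $d_G(u,v)>\tau_u$ and $v\notin B^*$, then $(u,v)$ is a violation, so it is covered.

For a fixed $a$, the expected number of vertices of $B$ strictly farther from $a$ than all of $Q$ is at most $|B|/r^3$. Thus $\mathbb E|B^*|\le|B|/r^2$. We cover all of $A\times B^*$ by further products of the required size, and their expected number is at most $2r$. ∎

**Lemma 12.** *After the preprocessing of Section 2, $\mathrm{Far}(A,B)$ can be solved in $(|A|+|B|)^{4/3}n^{o(1)}$ expected time.*

*Proof.* Put $r=\lceil2^{\sqrt{\log_2 n}}\rceil$, and let $N=r^{3t}$ be the least power of $r^3$ that is at least $|A|+|B|$. Apply the two parts of Lemma 11 alternately. When one of the two sets has at most $r^3$ vertices, evaluate all its pairs directly.

After $i$ double steps, both sets have size at most $N/r^{3i}$. The expected number of instances is at most $(Cr^4\log^2r)^i$ for a constant $C$. The total expected time is therefore
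$$r^{O(1)}\log^{O(1)}n\cdot\sum_{i=0}^{t}(Cr^4\log^2r)^i\,\frac N{r^{3i}}\ \le\ n^{o(1)}(C\log^2r)^t\,N^{4/3}.$$
Since $t=O(\sqrt{\log n})$, we have $(C\log^2r)^t=n^{o(1)}$. Finally, $N\le r^3(|A|+|B|)$. ∎

Take $A=B=V(G)$. To bound the time with high probability, stop any run that exceeds twice the expected bound and restart it, at most $O(\log n)$ times. Theorem 9 follows.

**Corollary 13.** *Theorem 9 also holds if we are given a set $Z$ of $O(1)$ vertices such that $G-Z$ has bounded Euler genus.*

*Proof.* Run Dijkstra's algorithm from each vertex of $Z$. This handles all pairs with an endpoint in $Z$. Join the components of $G-Z$ by bridges longer than the total length of $G$, which keeps the genus bounded. Let $d'$ be the resulting metric. For $u,v\notin Z$ and any threshold $t_u$, we have $d_G(u,v)>t_u$ exactly when
$$d'(u,v)>t_u\quad\text{and}\quad d_G(z,v)>t_u-d_G(u,z)\ \text{ for all }z\in Z.$$
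The second condition is an orthogonal range query on the points $(d_G(z,v))_{z\in Z}$. Given one threshold for each $u$, a range tree expresses the pairs satisfying it as products $A_i\times B_i$ with $\sum_i(|A_i|+|B_i|)=\tilde O(n)$. Applying Lemma 12 to each product, with the metric $d'$, tests all thresholds in $n^{4/3+o(1)}$ time. A simultaneous binary search over the integers needs polylogarithmically many rounds. ∎

## 5 Hardness via Convolution

In *Convolution-3SUM* we are given integer sequences $f_1,f_2,f_3$, indexed by $0,\dots,m-1$, with entries of absolute value $m^{O(1)}$. We must decide whether $f_1(i)+f_2(j)=f_3(i+j)$ for some $i,j$. This problem has a truly subquadratic randomized algorithm if and only if integer 3SUM does [17].

We encode the index triples as incidences between points $(x,y)$ and lines $y=ax+b$, using Elekes's standard extremal grid for the Szemerédi–Trotter theorem. Our graph will offer two routes between a point and a line, whose lengths vary in opposite directions.

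### 5.1 Restricting to Products

Put $N=\lceil\sqrt m\rceil$ and $[N]=\{1,\dots,N\}$. In a *product instance*, the sequences $f_1,f_2,f_3$ are indexed by $[N^2]$, $\{0,\dots,N^2-1\}$ and $[2N^2]$, respectively. Their values lie in $\{0,\dots,M\}$, where $1\le M\le m^{O(1)}$. The question is whether
$$f_1(ax)+f_2(b)=f_3(ax+b)\tag{3}$$
for some $a,x\in[N]$ and $0\le b<N^2$.

**Lemma 14.** *Convolution-3SUM reduces, with high probability, to $m^{o(1)}$ product instances.*

*Proof.* Add a large number to $f_1$ and $f_2$, and twice that number to $f_3$, so that all entries lie in $\{1,\dots,M\}$. Draw $t$ uniformly from $\{-N^2,\dots,N^2-1\}$. Replace $f_1(i)$ by $f_1(i+t)$ and $f_3(i)$ by $f_3(i+t)$. Give undefined entries of $f_1$ and $f_2$ the value $M$, and those of $f_3$ the value $0$. These entries belong to no solution.

A solution $(i,j)$ survives if $i-t$ is a product of two numbers in $[N]$. An integer up to $N^2$ has $N^{o(1)}$ divisors, so there are $N^{2-o(1)}$ distinct products. The solution therefore survives with probability $N^{-o(1)}$, and $m^{o(1)}$ independent trials suffice. ∎

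### 5.2 Building the Graph

Put $L=(N^2+2)M$. For a function $\varepsilon\colon[N]^2\to\{0,\dots,M\}$, define a plane graph $\Gamma(\varepsilon)$ on the grid points $\{0,\dots,N\}^2\setminus\{(0,0)\}$. For all $i,j\in[N]$ it has three edges:

- a *row edge* from $(i,j-1)$ to $(i,j)$, of length $L(2N-i)$;
- a *column edge* from $(i,j)$ to $(i-1,j)$, of length $2NL$;
- a *diagonal* from $(i,j-1)$ to $(i-1,j)$, whose length is the sum of these two lengths minus $\varepsilon(i,j)$.

**Lemma 15.** *In $\Gamma(\varepsilon)$, the distance from $(x,0)$ to $(0,a)$ is $L\bigl(2N(x+a)-ax\bigr)-\varepsilon(x,a)$.*

*Proof.* First consider a walk without diagonals, and let $i\ge x$ be the largest row it visits. It uses at least $2i-x$ column edges and at least $a$ row edges. Its length divided by $L$ is an integer, and is at least
$$2N(2i-x)+a(2N-i)=2N(x+a)-ax+(i-x)(4N-a).$$
Only one walk attains $2N(x+a)-ax$: the path that follows row $x$ and then column $a$. Every other walk is longer by at least $L$.

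Now take a simple path that may use diagonals, and replace each diagonal by its two edges. This adds at most $N^2M<L$ to its length. Hence a shortest path expands to the optimal walk above. That walk admits exactly one diagonal, at its turn $(x,a)$. ∎

Write $\bar a=N+1-a$. We use two grids:

- $\Gamma_1=\Gamma(\varepsilon_1)$ with $\varepsilon_1(x,a)=f_1(ax)$;
- $\Gamma_2=\Gamma(\varepsilon_2)$ with $\varepsilon_2(x,\bar a)=M-f_1(ax)$.

Put $\theta(x,a)=Lax+f_1(ax)$. By Lemma 15,
$$\begin{aligned}
d_{\Gamma_1}\bigl((x,0),(0,a)\bigr)&=\varphi_1(x)+\psi_1(a)-\theta(x,a),\\
d_{\Gamma_2}\bigl((x,0),(0,\bar a)\bigr)&=\varphi_2(x)+\psi_2(a)+\theta(x,a),
\end{aligned}\tag{4}$$
where
$$\varphi_1(x)=2NLx,\quad\psi_1(a)=2NLa,\quad\varphi_2(x)=(N-1)Lx,\quad\psi_2(a)=2NL\bar a-M.$$
Let $p_y=Ly+f_3(y)$ and $q_b=Lb+f_2(b)$. Both sequences are strictly increasing. All values of $p,q,\theta,\varphi_i,\psi_i$ lie between $0$ and $J:=3N^2L$. Put $\Lambda=100NJ$.

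We complete the graph in four steps.

1. For each $x\in[N]$, join $(x,0)$ in $\Gamma_1$ to $(x,0)$ in $\Gamma_2$ by a path with interior vertices $u_{x,y}$, for $y\in[2N^2]$. Along this path, $u_{x,y}$ has distance $\Lambda+p_y-\varphi_1(x)$ from the first end and $\Lambda-p_y-\varphi_2(x)$ from the second.
2. For each $a\in[N]$, join $(0,a)$ in $\Gamma_1$ to $(0,\bar a)$ in $\Gamma_2$ by a path with interior vertices $v_{a,b}$, for $0\le b<N^2$. Along this path, $v_{a,b}$ has distance $\Lambda-q_b-\psi_1(a)$ from the first end and $\Lambda+q_b-\psi_2(a)$ from the second.
3. Add *rungs* $u_{x,1}u_{x+1,1}$ and $v_{a,0}v_{a+1,0}$, for $x,a<N$, each of length $5J$.
4. Let $\Omega$ be the total length of all edges so far. Attach a leaf to every $u_{x,y}$ and every $v_{a,b}$ by an edge of length $\Omega$.

The graph has $O(N^3)$ vertices and positive integer lengths bounded by $N^{O(1)}$.

It also embeds in the projective plane. The outer face of each grid contains $(N,0),\dots,(1,0),(0,1),\dots,(0,N)$ in this order. So each grid can be drawn in a rectangle with its two groups of terminals on opposite ends, both increasing from bottom to top. The paths of step 1, with their rungs and leaves, fit in a third rectangle, and those of step 2 in a fourth. The four rectangles are glued end to end in a cycle. Exactly one gluing reverses the order, through $a\mapsto\bar a$. The result is a Möbius band.

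**Lemma 16.** *The diameter equals $2\Omega+2\Lambda$ if (3) has a solution, and is smaller otherwise.*

*Proof.* Fix $u=u_{x,y}$ and $v=v_{a,b}$, and put
$$\Delta=p_y-q_b-\theta(x,a)=L(y-ax-b)+f_3(y)-f_2(b)-f_1(ax).$$
By (4), the direct route from $u$ to $v$ through $\Gamma_1$ has length $2\Lambda+\Delta$. The one through $\Gamma_2$ has length $2\Lambda-\Delta$. In particular, the distance is at most $2\Lambda$.

Call the first and last edges of the paths in steps 1 and 2 *long*. Each has length at least $\Lambda-2J$, and every path from $u$ to $v$ uses at least two of them. A path that also uses a third long edge or a rung is longer than $2\Lambda$. Thus one of the direct routes is shortest, and the distance is $2\Lambda-|\Delta|$.

The leaves at $u$ and $v$ therefore have distance $2\Omega+2\Lambda-|\Delta|$, where $|\Delta|\le2J$. Two leaves of the same kind have distance at most $2\Omega+7NJ$, using the rungs. Any other pair has distance at most $2\Omega$. Hence the diameter is $2\Omega+2\Lambda-\min|\Delta|$.

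Finally, $|f_3(y)-f_2(b)-f_1(ax)|\le2M<L$. So $\Delta=0$ exactly when $y=ax+b$ and (3) holds. ∎

Since $N^3=O(m^{3/2})$, Lemmas 14 and 16 give our second theorem.

**Theorem 17.** *Let $c\ge1$. Suppose that the diameter of an undirected projective-planar graph with polynomially bounded positive integer lengths can be computed in $O(n^c)$ time. Then Convolution-3SUM can be solved in $m^{3c/2+o(1)}$ randomized time.*

## 6 Conclusions

Eccentricities on a fixed surface can be computed in $n^{4/3+o(1)}$ time. On the projective plane, lowering this exponent by $\delta$, even for the diameter alone, would put the exponent of Convolution-3SUM at or below $2-3\delta/2$.

The reduction uses edge weights, and it needs the twist of the Möbius band to obtain the two signs in (4). It gives no lower bound for unweighted graphs or for orientable surfaces.

The algorithm needs undirected edges in Lemma 3, because a directed shortest path may cross a root path many times. It would be interesting to obtain the same bound for directed graphs, and for every class that excludes a fixed minor. Corollary 13 handles apices, but our unfolding does not handle vortices.

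## References

1. A. Abboud, S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. FOCS 2016.
2. A. Abboud, S. Mozes, O. Weimann. What else can Voronoi diagrams do for diameter in planar graphs? ESA 2023.
3. E. Arseneva, M.-K. Chiu, M. Korman, A. Markovic, Y. Okamoto, A. Ooms, A. van Renssen, M. Roeloffzen. Rectilinear link diameter and radius in a rectilinear polygonal domain. arXiv:1712.05538.
4. I. Boneh, S. Golan, S. Mozes, D. Prigan, O. Weimann. Faster construction of a planar distance oracle with $\tilde O(1)$ query time. arXiv:2503.18425.
5. S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. *ACM Trans. Algorithms*, 2019.
6. T. M. Chan, H.-C. Chang, J. Gao, S. Kisfaludi-Bak, H. Le, D. W. Zheng. Truly subquadratic time algorithms for diameter and related problems in graphs of bounded VC-dimension. arXiv:2510.16346.
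7. K. L. Clarkson, P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.*, 1989.
8. D. Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.
9. V. Fredslund-Hansen, S. Mozes, O. Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187.
10. P. Gawrychowski, H. Kaplan, S. Mozes, M. Sharir, O. Weimann. Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time. *SIAM J. Comput.*, 2021.
11. K. Kluk, Ma. Pilipczuk, Mi. Pilipczuk, G. Stamoulis. Faster diameter computation in graphs of bounded Euler genus. ICALP 2025.
12. M. Kutz. Computing shortest non-trivial cycles on orientable surfaces of bounded genus in almost linear time. SoCG 2006.
13. J. Matoušek. Range searching with efficient hierarchical cuttings. *Discrete Comput. Geom.*, 1993.
14. B. Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. *SIAM J. Discrete Math.*, 1999.
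15. S. Mozes, D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313.
16. K. Mulmuley, U. V. Vazirani, V. V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.
17. M. Pătraşcu. Towards polynomial lower bounds for dynamic problems. STOC 2010.
18. L. Roditty, V. Vassilevska Williams. Fast approximation algorithms for the diameter and radius of sparse graphs. STOC 2013.
19. M. Sharir, P. K. Agarwal. *Davenport–Schinzel Sequences and Their Geometric Applications.* Cambridge University Press, 1995.
20. D. W. Zheng. Preprint on the diameter of real-weighted minor-free digraphs, 2026, as cited in [21].
21. D. W. Zheng, D. Prigan. Faster planar diameter using pseudoline envelopes. arXiv:2611.05019.
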